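# The structure of Kähler homogeneous manifolds of arbitrary non-compact dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahmadi and Gilligan described the Kähler homogeneous manifolds of complex Lie groups whose non-compact dimension is two. We prove a structure theorem with no restriction on the non-compact dimension or on the group. Every Kähler homogeneous manifold is a bundle of Cousin groups over a bundle of Stein manifolds over a flag manifold, and its fundamental group is virtually nilpotent. When the flag manifold is a point, we obtain a necessary and sufficient Kähler criterion. The results answer questions of Akhiezer, of Gilligan–Oeljeklaus, and of Gilligan–Miebach–Oeljeklaus.

## 1. Introduction

A *homogeneous manifold* is a quotient $X=G/H$ of a connected complex Lie group by a closed complex subgroup. Kähler metrics are not assumed invariant. The *non-compact dimension* $d_X$ is the real codimension of the top non-vanishing homology group of $X$ with $\mathbb Z_2$ coefficients.

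A *Cousin group* is a group $\mathbb C^n/\Lambda$, possibly trivial, with only constant holomorphic functions. The *holomorphic reduction* of $X$ is the homogeneous fibration that identifies points not separated by $\mathcal O(X)$. A *parabolic subgroup* $P\subset G$ is the preimage of a parabolic subgroup of $G/\operatorname{Rad}G$, so $G/P$ is a flag manifold.

### Previous results

Kähler homogeneous manifolds have been described for $d_X=0$ by Borel–Remmert [BR], for $d_X=1$ by Gilligan–Oeljeklaus–Richthofer [GOR], and for $d_X=2$ by Ahmadi–Gilligan [AG].

To my knowledge, earlier structure theorems for larger $d_X$ all need other hypotheses. They treat $G$ semisimple [Be, BO], reductive [GMO], or solvable [HO, OR2, GO]. For arbitrary $G$, Gilligan [G2] proves that the base of the holomorphic reduction is Stein and that its fibre has only constant holomorphic functions, provided $X$ has a continuous plurisubharmonic (psh) exhaustion.

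Suppose that $\mathcal O(G/H)=\mathbb C$ and that $H$ lies in no proper parabolic subgroup. Akhiezer [Ak] asked whether every right $H$-invariant hypersurface in $G$ is invariant under $[G,G]$. Gilligan and Oeljeklaus [GO] asked, more strongly, whether such a $G/H$ is a Cousin group if it is Kähler. Special cases are treated in [OR1, G1, GO, AG]. Gilligan, Miebach and Oeljeklaus [GMO] asked whether $(SL_2(\mathbb C)\ltimes\mathbb C^3)/\Gamma$ is Kähler when $\Gamma$ is one of Margulis' free groups acting properly on $\mathbb R^3$.

### New results

**Theorem 1.** *The fundamental group of a Kähler homogeneous manifold is finitely generated and virtually nilpotent. In particular, if $\Gamma$ is discrete and $G/\Gamma$ is Kähler, then $\Gamma$ is virtually nilpotent.*

This applies to all Stein homogeneous manifolds. It also shows that the Margulis quotients are never Kähler.

**Theorem 2.** *Let $X=G/H$ be Kähler. Let $P$ be minimal among the parabolic subgroups containing $H$, and let $P/H\to P/I$ be the holomorphic reduction. The fibrations*
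$$G/H\longrightarrow G/I\longrightarrow G/P$$
*have the following properties.*

1. *The first fibre $C=I/H$ is a Cousin group, and the second fibre $Z=P/I$ is Stein.*
2. *A finite cover of $Z$ has the form $S\times_L(\mathbb C^a\times N/\Delta)$. Here $S$ is semisimple, $L\subset S$ is connected and reductive, $N$ is simply connected and nilpotent, and $\Delta$ is a lattice in a real form of $N$. Moreover,*
$$d_X=d_C+d_Z,\qquad d_Z=\dim_{\mathbb C}S/L+2a+\dim_{\mathbb C}N.$$
3. *A finite cover of $X$ is a principal $C$-bundle over a finite cover of $G/I$. If $C$ is compact, this bundle has a flat holomorphic connection.*

**Theorem 3.** *Suppose that $H$ lies in no proper parabolic subgroup of $G$. Then $G/H$ is Kähler if and only if a finite cover of it is biholomorphic to $\widetilde Z\times_D C$. Here $C$ is a Cousin group, $D\cong(\mathbb C^*)^k$ is a closed subgroup of $C$ with $k\ge0$, and $\widetilde Z$ is a principal $D$-bundle over a Stein manifold.*

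Theorem 3 always applies to the fibre $P/H$ in Theorem 2. For small $d_X$ this gives an explicit list. Let $Q_2$ be the affine quadric surface. Let $\mathcal H$ be the quotient of the three-dimensional complex Heisenberg group by its integer points.

**Corollary 4.** *A Kähler homogeneous manifold with $d_X\le3$ is a homogeneous bundle over a flag manifold whose fibre is finitely covered by one of the following.*

*(a) A product $C\times Z$, with $C$ a Cousin group, $d_C+d_Z=d_X$, and $Z$ in this table:*

| $d_Z$ | $Z$ |
|---|---|
| 0 | a point |
| 1 | $\mathbb C^*$ |
| 2 | $\mathbb C$, $(\mathbb C^*)^2$, $Q_2$ |
| 3 | $\mathbb C\times\mathbb C^*$, $(\mathbb C^*)^3$, $\mathcal H$, $Q_2\times\mathbb C^*$, $SL_2(\mathbb C)$ |

*(b) Only when $d_X=3$: $SL_2(\mathbb C)\times_{\mathbb C^*}C$ or $\mathcal H\times_{\mathbb C^*}C$, with $C$ a Cousin group and $d_C=1$. The group $\mathbb C^*$ acts on the first factor as a maximal torus, respectively as the centre, and on $C$ through a proper homomorphism $\mathbb C^*\to C$.*

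*All manifolds in (a) and (b) are Kähler and homogeneous.*

**Corollary 5.** *The questions of Akhiezer and of Gilligan–Oeljeklaus both have affirmative answers.*

When $P\ne G$, our conditions are necessary but not sufficient. For example, the quotient of $SL_2(\mathbb C)$ by an infinite cyclic unipotent group has $P/H\cong(\mathbb C^*)^2$, but it is not Kähler [BO]. We do not reprove the further splittings over the flag manifold obtained in [AG] for $d_X=2$.

### Method

The main task, carried out in Sections 2–5, is to exclude free subgroups. A discrete free group gives rise to a manifold foliated by complex leaves. By induction through the unipotent radical, we show that this manifold carries a compactly supported positive $\partial\bar\partial$-closed current and no leafwise Kähler form.

Several tools come from earlier work:

- Hahn–Banach duality for currents, from Sullivan [Su] and Sibony [Si].
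- Smoothing by the group action, from [OR2].
- Boundary distance along group orbits, from Hirschowitz [Hi].
- Convexity and Fourier expansion on reductive groups, as in [Be] and [BaO].

A going-up theorem for pseudoconcavity under different hypotheses, with a split discrete group and a diagonalizable action, appears in [FG].

### Quoted results

Besides standard Lie theory and complex analysis, we use the following.

**(Q1)** Let $R/H$ be homogeneous with $R$ solvable, and let $R/H\to R/I$ be its holomorphic reduction. Then $R/I$ is Stein and has virtually nilpotent fundamental group [HO]. If $R/H$ is Kähler, then $I/H$ is a Cousin group [OR2], on which a finite-index subgroup of $I$ acts by translations [GO, Theorem 1].

**(Q2)** If $\Gamma$ is discrete in a connected Lie group $G$, the closure of its image in $G/\operatorname{Rad}G$ has solvable identity component (Auslander; see [Ra, Theorem 8.24]).

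**(Q3)** A complex linear group without non-abelian free subgroups is virtually solvable [Ti].

**(Q4)** A holomorphic bundle with Stein base, Stein fibre and a connected complex Lie structure group is Stein [MM].

**(Q5)** A simply connected complex Lie group has a faithful holomorphic representation. In it, the commutator subgroup is algebraic (Chevalley). A non-reductive algebraic subgroup of a semisimple group lies in a proper parabolic subgroup [Hu, §30].

## 2. A foliation attached to a free group

Give $\Gamma$ the discrete topology. If $\Gamma$ is torsion-free, a homomorphism from $\Gamma$ to a Lie group is proper exactly when it is injective with discrete image.

**Definition.** Let $G$ be a connected complex linear algebraic group. Let $A\neq1$ be a connected normal algebraic subgroup with $[\mathfrak a,\mathfrak a]=\mathfrak a$, and let $\Gamma$ be a torsion-free Zariski dense subgroup of $G$. The triple $(G,A,\Gamma)$ is *admissible* if:

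- **(A1)** $\Gamma\to G/A$ is not proper.
- **(A2)** Every ideal $\mathfrak b\subsetneq\mathfrak a$ of $\mathfrak g$ lies in the Lie algebra of a normal algebraic subgroup $N$ for which $\Gamma\to G/N$ is proper.

Taking $\mathfrak b=0$ shows that $\Gamma$ is discrete in $G$. If $B\subsetneq A$ is algebraic and normal in $G$, then $(G/B,A/B,\Gamma)$ is admissible: in (A2), replace $N$ by $NB$, which contains $N$ with finite index.

**Lemma 2.1.** *Let $\Gamma_0$ be a discrete non-abelian free subgroup of a complex linear algebraic group $G_0$. There is an admissible triple with $G\subset G_0$ and $\Gamma\subset\Gamma_0$.*

*Proof.* Choose a non-abelian subgroup $\Gamma\subset\Gamma_0$ with minimal Zariski closure $G$. Nontrivial normal subgroups of $\Gamma$ are non-abelian, hence Zariski dense in $G$. So $\Gamma$ meets every proper normal algebraic subgroup of $G$ trivially. In particular, $G$ is connected and perfect.

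Let $S_1,\dots,S_r$ be the adjoint simple quotients of $G$, and put $S_J=\prod_{j\in J}S_j$. For a normal algebraic subgroup $N$, let $J(N)$ be the set of $j$ for which $N$ maps trivially to $S_j$. Then
$$\Gamma\to G/N\text{ proper}\quad\Longrightarrow\quad\Gamma\to S_{J(N)}\text{ proper}.\tag{1}$$
Indeed, $J(N)\neq\emptyset$, so the second map is injective. By (Q2), the closure of its image has solvable Lie algebra. The complex span of that algebra is an ideal by Zariski density, so it is zero.

Choose $J$ maximal such that $\Gamma\to S_J$ is not proper; the empty set has this property. By (1) with $N=1$, we have $J\ne\{1,\dots,r\}$. Let $\mathfrak a$ be the ideal generated by the simple Levi factors $\mathfrak s_i$ with $i\notin J$. It is perfect, hence algebraic. Since $J(A)=J$, (1) gives (A1).

If $\mathfrak b\subsetneq\mathfrak a$ is an ideal, then $\mathfrak a/\mathfrak b$ is not solvable. Hence $\mathfrak b$ maps to zero in some $\mathfrak s_i$ with $i\notin J$. The kernel of $G\to S_{J\cup\{i\}}$ satisfies (A2). ∎

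Until the end of Section 5, fix an admissible triple and put
$$M=\overline{A\Gamma},\qquad X=M/\Gamma,\qquad x_0=e\Gamma,$$
with closure in the usual topology. The $A$-orbits foliate the real manifold $X$ by complex leaves, whose tangent spaces we identify with $\mathfrak a$. The group $M$ acts transitively and permutes the leaves holomorphically. By Zariski density, **every $\operatorname{Ad}\Gamma$-invariant complex subspace of $\mathfrak a$ is an ideal of $\mathfrak g$.**

A *form* is a smooth real leafwise $(1,1)$-form, that is, a smooth map from $X$ to the Hermitian forms on $\mathfrak a$. It is *closed* if it is closed on each leaf. Fix a constant positive definite form $\kappa$. For $\xi\in\mathfrak a$, write
$$\xi f(x)=\partial_z f(\exp(z\xi)x)|_{z=0},\qquad (\mathcal Lf)_x(\xi)=\partial_z\partial_{\bar z}f(\exp(z\xi)x)|_{z=0}.$$
For continuous $f$, inequalities for the Levi form $\mathcal Lf$ are meant in the sense of distributions on each leaf.

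A *current* is a continuous linear functional on the Fréchet space of forms, so it has compact support. It is *positive* if it is nonnegative on semipositive forms. It is *harmonic* if it vanishes on all $\mathcal Lf$. A positive current can be written as
$$T(\theta)=\int\theta_x(\xi)\,d\mu(x,\xi),$$
where $\mu$ is a positive measure on the product of $X$ with the unit sphere of $\mathfrak a$. We call $T$ *tangent to* a subspace $\mathfrak b$ if $\xi\in\mathfrak b$ for $\mu$-almost every $(x,\xi)$.

*Smoothing* means averaging the $M$-translates of an object against a smooth compactly supported probability density on $M$. By transitivity, it turns locally bounded Borel functions, forms with measure coefficients, and currents into smooth objects. It preserves positivity, closedness and harmonicity. It approximates the identity as the support shrinks to $e$. In particular, if $f$ is continuous and $\mathcal Lf\ge\theta$ near a compact set, then $f$ is a uniform limit there of smooth functions with Levi form at least $\theta-\varepsilon\kappa$.

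**Theorem 2.2.** *For every admissible triple:*

- **(C)** *$X$ carries a nonzero positive harmonic current.*
- **(N)** *Every closed semipositive form on $X$ is zero.*

## 3. Consequences of (C)

**Lemma 3.1.**

*(a) If a compact set $E$ supports no nonzero positive harmonic current, then some smooth $f$ has $\mathcal Lf>0$ on $E$.*

*(b) If $T\neq0$ is positive and harmonic and $f$ is smooth, then $\mathcal Lf$ fails to be positive definite at some maximum point of $f|_{\operatorname{supp}T}$.*

*(c) Such a $T$ is not tangent to any proper $\Gamma$-invariant complex subspace $\mathfrak b\subset\mathfrak a$.*

*Proof.* (a) Otherwise the subspace $\{\mathcal Lf|_E\}$ misses the open convex cone of positive definite continuous forms on $E$. Hahn–Banach gives the excluded current.

(b) Otherwise $\mathcal Lf>0$ on $\operatorname{supp}T\cap\{f\ge t-\varepsilon\}$, where $t$ is the maximum and $\varepsilon$ is small. Take a smooth convex function $h$ that vanishes on $(-\infty,t-\varepsilon]$ and has $h'(t)>0$. Then $T(\mathcal L(h\circ f))>0$, a contradiction.

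(c) Take $N$ from (A2). Then $G/\Gamma\to(G/N)/\Gamma$ is a principal bundle with Stein fibre $N$. A partition of unity on the base gives a smooth $f$ that is strictly psh on each fibre. If $T$ were tangent to $\mathfrak b$, we would have $T(\mathcal Lf)>0$. ∎

**Proposition 3.2.** *Assume (C).*

*(i) For each compact set there is a smooth positive harmonic current whose density is positive definite on that set.*

*(ii) Let $B_1,\dots,B_k$ be nonempty open sets contained in a compact set $E$. There are a compact set $E'\supset E$ and a constant $c$ such that*
$$\max_{E'}\psi\le\sup_{B_j}\psi+c\varepsilon\qquad(1\le j\le k)\tag{2}$$
*whenever $\varepsilon>0$ and $\psi$ is continuous with $\mathcal L\psi\ge-\varepsilon\kappa$ near $E'$.*

*(iii) Continuous leafwise holomorphic functions on $X$ are constant. Smooth leafwise closed $(1,0)$-forms vanish.*

*(iv) If $f_n$ are smooth real functions and $\mathcal Lf_n\to0$ in $C^\infty$, then $\xi f_n\to0$ locally uniformly for every $\xi\in\mathfrak a$.*

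*Proof.* (i) The density of a smooth positive current at a point is a semipositive tensor in $\mathfrak a\otimes\bar{\mathfrak a}$. Let $\mathfrak b$ be the sum of the ranges of these tensors at $x_0$, over all smooth positive harmonic currents. It is $\Gamma$-invariant, hence an ideal. By transitivity, all these currents are tangent to $\mathfrak b$. Smoothing gives a nonzero one, so $\mathfrak b=\mathfrak a$ by Lemma 3.1(c). Now take finite sums of translates.

(ii) By Zorn's lemma and weak compactness, there is a minimal compact set $E_0$ supporting a positive harmonic current $T$ with $T(\kappa)=1$. Translate so that $x_0\in E_0$. Let $\widetilde E_0\supset\Gamma$ be its preimage in $M$.

*The set $\widetilde E_0$ generates a dense subgroup of $M$.* Let $M_0$ be the closed subgroup it generates. Choose a smooth $f$ equal, near $E_0$, to the squared distance from the submanifold $M_0/\Gamma$. On $E_0$, the form $\mathcal Lf$ is semipositive with kernel $\{\xi\in\mathfrak a:\mathbb C\xi\subset\mathfrak m_0\}$. Since $T(\mathcal Lf)=0$, the current is tangent to this $\Gamma$-invariant subspace. Lemma 3.1(c) gives $A\subset M_0$, so $M_0=M$.

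Fix $B=B_j$. Call a compact set $E_1\supset B$ *good* if $\max_{E_1}\psi-\sup_B\psi$ is bounded above over all smooth $\psi$ with $\mathcal L\psi\ge-\kappa$ on $E_1$. The set $\bar B$ is good, and finite unions of good sets are good.

Suppose that $mE_0$ meets the interior of a good set $E_1$. Choose an open set $B'\Subset\operatorname{int}E_1$ meeting $mE_0$. By minimality and Lemma 3.1(a), some $\rho$ has $\mathcal L\rho>2\kappa$ on $mE_0\setminus B'$. If $\mathcal L\psi\ge-2\kappa$ on $mE_0$, Lemma 3.1(b) applied to $\psi+\rho$ gives
$$\max_{mE_0}\psi\le\sup_{B'}\psi+2\max_{mE_0}|\rho|.$$
Choose a compact identity neighbourhood $W\subset M$ with $WB'\subset E_1$ and $w^*\kappa\le2\kappa$ for $w\in W$. Applying the inequality to $\psi\circ w$ shows that $E_1\cup WmE_0$ is good.

Let $\Omega\subset M$ be the preimage of the union of the interiors of all good sets. We have shown that every translate $m\widetilde E_0$ meeting $\Omega$ lies in $\Omega$. So $\Omega$ is invariant under right multiplication by $\widetilde E_0$ and by $\widetilde E_0^{-1}$. Being open and nonempty, it equals $M$.

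Thus for each $j$ the set $E$ lies in a set $E_j'$ that is good for $B_j$. Every $E_j'$ contains every $B_i$, so $E'=\bigcup_jE_j'$ is good for all the $B_j$. Scaling and smoothing give (2).

(iii) By (2), a continuous leafwise psh function has the same supremum on every nonempty open set, so it is constant. This proves the first assertion. The coefficients of a leafwise closed $(1,0)$-form are leafwise holomorphic, hence constant. Closedness then says that the form vanishes on $[\mathfrak a,\mathfrak a]=\mathfrak a$.

(iv) Define $g_n:X\to\mathfrak a^*$ by $g_n(\xi)=\xi f_n$. Its leafwise $\bar\partial$-derivatives tend to zero in $C^\infty$. If the assertion fails, pass to a subsequence and rescale so that $\max_E|g_n|=1$, where $E$ is compact with nonempty interior.

Take $E'$ from (ii), containing any prescribed compact set, with $B_1=\operatorname{int}E$. Put $m_n=\max_{E'}|g_n|$. Near $E'$ we have $\mathcal L|g_n|^2\ge-o(1)m_n\kappa$. Hence (2) gives $m_n^2\le1+o(1)m_n$, and so $m_n\to1$.

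Choose $x_n\in E$ with $|g_n(x_n)|=1$. By the interior estimates for $\bar\partial$, a subsequence of the maps $a\mapsto g_n(ax_n)$ converges locally uniformly to a holomorphic map $g:A\to\mathfrak a^*$. It satisfies $|g|\le1=|g(e)|$, so it is a nonzero constant. As a limit of $\partial$-closed forms, it vanishes on $[\mathfrak a,\mathfrak a]=\mathfrak a$. This is a contradiction. ∎

## 4. Theorem 2.2 when $A$ is semisimple

Dividing by the finite centre of $A$ replaces $X$ by a finite unramified quotient. Both (C) and (N) pass from that quotient to $X$, by summing forms over the sheets. We may therefore assume that $A$ is adjoint.

Then $G=A\times G''$ and $M=A\times M''$. Write $\gamma=(\gamma',\gamma'')$ for $\gamma\in\Gamma$. The first components are Zariski dense in $A$, and the second components are dense in $M''$. By (A1) and discreteness, there are $\gamma_n\in\Gamma$ with
$$\gamma_n'\to\infty,\qquad\gamma_n''\to e.\tag{3}$$
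Let $K\subset A$ be a maximal compact subgroup.

### Proof of (N)

The common kernel at $x_0$ of all closed semipositive forms is $\Gamma$-invariant. So it is an ideal $\mathfrak b$, and it is their common kernel at every point. Suppose $\mathfrak b\ne\mathfrak a$. A convergent series of such forms gives a form $\omega$ with kernel exactly $\mathfrak b$ everywhere. By Cartan's formula it descends to the manifold of the triple $(G/B,A/B,\Gamma)$. We may thus assume $\omega>0$. By averaging, we may also assume that $\omega$ is $K$-invariant.

The group $A$ is Stein and $H^2(A,\mathbb R)=0$. So the lift of $\omega$ to $A\times\{l\}$ equals $\mathcal L\varphi_l$ for a left $K$-invariant function with $\varphi_l(e)=0$. This function is unique. Indeed, if $h$ is $K$-invariant and pluriharmonic, then $\partial h$ is a closed $A$-invariant form, hence zero. By the open mapping theorem, $\varphi_l$ depends continuously on $l$. By uniqueness,
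$$\varphi_{l\gamma''}(a\gamma')-\varphi_l(a)\quad\text{is independent of }a.\tag{4}$$

Let $\Sigma=K\backslash A$ be the symmetric space, with base point $o$. Its geodesics are $t\mapsto K\exp(t\xi)a$ with $\xi\in i\mathfrak k$. For $\xi\ne0$, the function $z\mapsto\varphi_l(\exp(z\xi)a)$ is strictly subharmonic and independent of $\operatorname{Im}z$. So $\varphi_l$ is strictly convex on $\Sigma$.

Put $\varphi=\varphi_e$. For a point $x$ of the visual boundary, define
$$\sigma(x)=\lim_{t\to\infty}\varphi(c(t))/t\in(-\infty,\infty],$$
where $c$ is a unit speed ray to $x$. This does not depend on the ray. If $c_1$ is another ray to $x$, the segments from $c_1(0)$ to $c(t)$ converge to $c_1$, so convexity bounds the slope along $c_1$ by the slope along $c$. Strict convexity gives
$$\sigma(x)+\sigma(y)>0\quad\text{if }x,y\text{ are the two ends of a geodesic}.\tag{5}$$

Pass to a subsequence in (3) such that $o(\gamma_n')^{\pm1}\to x^\pm$. Let $c^\pm$ be the rays from $o$ to $x^\pm$, and fix $t>0$. On the segment from $o$ to $o\gamma_n'$, let $p_n$ be at distance $t$ from the start and $q_n$ at distance $t$ from the end. Put $l_n=(\gamma_n'')^{-1}$. Convexity and (4) give
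$$\varphi(p_n)-\varphi(o)\le\varphi(o\gamma_n')-\varphi(q_n)=\varphi_{l_n}(o)-\varphi_{l_n}\big(q_n(\gamma_n')^{-1}\big).$$
In the limit, $\varphi(c^+(t))+\varphi(c^-(t))\le2\varphi(o)$. Hence $\sigma(x^+)+\sigma(x^-)\le0$. The same argument applies to $\beta^{-1}\gamma_n\beta$, so
$$\sigma(x^+\beta')+\sigma(x^-\beta')\le0\qquad\text{for all }\beta\in\Gamma.\tag{6}$$

Write $\gamma_n'=k_n\exp(t_n\xi_n)$ with $k_n\in K$, $t_n>0$, and unit vectors $\xi_n\in i\mathfrak k$. We may assume $k_n\to k$ and $\xi_n\to\xi$. The two ends of the geodesic $K\exp(t\xi)$ are $x^+$ and $x^-k$. Their stabilizers are opposite parabolic subgroups $P^+$ and $P^-$. Therefore $x^+$ and $x^-a$ are the ends of a geodesic whenever $a$ lies in the Zariski open set $kP^-P^+$.

Choose $\beta\in\Gamma$ with both $\beta'$ and its inverse in this set. By (5),
$$\sigma(x^+)+\sigma(x^-\beta')>0,\qquad\sigma(x^+\beta')+\sigma(x^-)>0.$$
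The sum of these inequalities contradicts the sum of the inequalities (6) for $e$ and for $\beta$. This proves (N).

### Proof of (C)

Give $A$ a right-invariant Riemannian metric. For a relatively compact open identity neighbourhood $O\subset M''$, put $\Gamma_O=\{\gamma\in\Gamma:\gamma''\in O\}$.

**Step 1.** *A Lipschitz psh function $\psi$ on $A$ with $\sup_{\gamma\in\Gamma_O}\psi(\gamma')<\infty$ is constant.*

Set
$$u(a,l)=\sup\{\psi(a\gamma'):\gamma\in\Gamma,\ l\gamma''\in O\}.$$
Every compact subset of $M''$ is covered by finitely many sets $\beta''O$, and also by finitely many sets $O\beta''$, with $\beta\in\Gamma$. With the Lipschitz bound, this shows that $u$ is locally bounded above and below. It is also lower semicontinuous and $\Gamma$-invariant, and it is Lipschitz and psh in $a$.

Let $\tilde u$ be a smoothing by a density supported in $A\times O$. Applying (N) to $\mathcal Le^{\tilde u}$ shows that $\tilde u$ is constant on leaves. Since $\tilde u(a,e)\ge\psi(a)-\mathrm{const}$, the function $\psi$ is bounded above. By Liouville's theorem it is constant.

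For an irreducible representation $\pi$ of $A$, choose a $K$-invariant Hermitian norm, and let $|\pi|$ be the length of its highest weight. There is a constant $c$, independent of $\pi$, such that
$$\dim\pi\le e^{c|\pi|},\qquad\|\pi(a)\|\le e^{c|\pi|\operatorname{dist}(a,e)}.\tag{7}$$

**Step 2.** *For each $R>0$ there is a finite set $F\subset\Gamma_O$ such that, for all $\pi$ and all vectors $v$,*
$$\max_{\gamma\in F}\|\pi(\gamma')v\|\ge e^{R|\pi|}\|v\|.$$

Otherwise there are nontrivial $\pi_n$ and unit vectors $v_n$ such that the functions
$$\psi_n(a)=|\pi_n|^{-1}\log\|\pi_n(a)v_n\|$$
satisfy $\psi_n(\gamma')\le R$ for the first $n$ elements $\gamma$ of $\Gamma_O$. These functions are psh, uniformly Lipschitz, and zero at $e$. By Step 1, a subsequence converges locally uniformly to zero.

Fix a strictly dominant $\xi\in i\mathfrak k$. Schur orthogonality gives
$$\int_K\|\pi_n(\exp(t\xi)k)v_n\|^2dk\ge\frac{\|\pi_n(\exp t\xi)\|^2}{\dim\pi_n}\ge e^{(c't-c)|\pi_n|}$$
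for $t>0$, with $c'>0$ independent of $n$. For a fixed large $t$, this contradicts $\psi_n\to0$ on $\exp(t\xi)K$.

**Step 3.** *Every compact set $Q\subset A$ lies in the holomorphically convex hull of $KF'$ for some finite $F\subset\Gamma_O$.*

Write a regular function as a finite sum $f(a)=\sum_\pi\operatorname{tr}(\pi(a)C_\pi)$. Then
$$\int_K|f(k\gamma')|^2dk=\sum_\pi\frac{\|\pi(\gamma')C_\pi\|_{HS}^2}{\dim\pi}.$$
For $F$ as in Step 2, it follows that $\|C_\pi\|\le(\dim\pi)^{1/2}e^{-R|\pi|}\max_{KF'}|f|$. If $R$ is large, (7) now gives
$$\max_Q|f|\le c''\max_{KF'}|f|$$
with $c''$ independent of $f$. Applying this to powers of $f$ removes $c''$. Regular functions are dense in $\mathcal O(A)$, which completes the step.

**Step 4.** Let $Q$ be a compact neighbourhood of $K$ in $A$, and let $O_1\Subset M''$ be nonempty and open. Given $l_0\in\bar O_1$, choose $\beta\in\Gamma$ and $O$ such that $l(\beta'')^{-1}O^{-1}\subset O_1$ for all $l$ near $l_0$. Apply Step 3 to $Q(\beta')^{-1}$ and multiply the resulting finite set on the right by $\beta$.

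By compactness of $\bar O_1$, we obtain finitely many finite sets $F_j\subset\Gamma$ with two properties. First, $Q$ lies in the hull of each $KF_j'$. Second, for each $l\in\bar O_1$ some $j$ satisfies $l(F_j'')^{-1}\subset O_1$.

Take a relatively compact Stein Runge open set $D\subset A$ containing $Q$ and all the $KF_j'$. If (C) fails, Lemma 3.1(a) gives $u$ with $\mathcal Lu>0$ on the image of $\bar D\times\bar O_1$. Holomorphic and psh hulls agree in $D$. For $l$ and $j$ as above, $\Gamma$-invariance therefore gives
$$\max_Q u(\cdot,l)\le\max_{KF_j'}u(\cdot,l)\le\max_{K\times\bar O_1}u.$$
At a point $(k,l)$ attaining the last maximum, the strictly psh function $u(\cdot,l)$ has a local maximum. This contradiction proves (C).

## 5. The inductive step

We finish the proof of Theorem 2.2 by induction on $\dim A$. The radical of the perfect group $A$ is unipotent. By Section 4 we may assume that it is nontrivial. Its centre $V$ is a vector group, normal in $G$.

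Let $Y$ be the manifold of the triple $(G/V,A/V,\Gamma)$. By induction, $Y$ satisfies (C) and (N), and hence Proposition 3.2.

The map $\pi:X\to Y$ is a principal $V$-bundle, holomorphic along leaves. Write the action as $x+v$, and fix a Hermitian norm on $V$. A partition of unity gives a smooth map $s:X\to V$ with $s(x+v)=s(x)+v$. For each real linear form $\ell$ on $V$, we have
$$\mathcal L(\ell\circ s)=\pi^*\Theta_\ell$$
for a closed form $\Theta_\ell$ on $Y$.

**Lemma 5.1.** *If $\ell\neq0$, then $T(\Theta_\ell)\ne0$ for some harmonic current $T$ on $Y$.*

*Proof.* Otherwise Hahn–Banach gives smooth functions $\psi_n$ with $\Theta_\ell+\mathcal L\psi_n\to0$ in $C^\infty$. Put $\tau_n=\ell\circ s+\psi_n\circ\pi$. Apply Proposition 3.2(iv) to differences of the $\psi_n$. It shows that, for each $\xi\in\mathfrak a$, the functions $\xi\tau_n$ converge locally uniformly. The limit $f_\xi$ is continuous and leafwise holomorphic.

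Write $\ell=2\operatorname{Re}\lambda$ with $\lambda$ complex linear. From $\tau_n(x+v)=\tau_n(x)+\ell(v)$ we obtain
$$f_\xi(x+v)=f_\xi(x)+\lambda([\xi,v]),\qquad f_v=\lambda(v)\qquad(v\in V).$$

Let $\mathcal F$ be the space of continuous leafwise holomorphic functions $f$ on $X$ such that $f(x+v)-f(x)=\lambda_f(v)$ for some $\lambda_f\in V^*$. It is $M$-invariant and contains all the $f_\xi$. By Proposition 3.2(iii) for $Y$, the map $f\mapsto\lambda_f$ is injective on $\mathcal F/\mathbb C$. Hence the map
$$\mathfrak a\to(\mathcal F/\mathbb C)^*,\qquad\xi\mapsto\big(f\mapsto\xi f(x_0)\big)$$
is already surjective on $V$. Its kernel $\mathfrak b$ is $\Gamma$-invariant, hence an ideal, and $\mathfrak a=\mathfrak b+V$. So $\mathfrak a/\mathfrak b$ is abelian and perfect, hence zero. Thus $\mathcal F=\mathbb C$.

The $f_\xi$ are therefore the constant coefficients of a $\partial$-closed form. They vanish because $\mathfrak a$ is perfect. This gives $\lambda=0$, a contradiction. ∎

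**Lemma 5.2.** *Suppose that $X$ fails (C). For every compact $E\subset Y$ and every $\varepsilon>0$, there are a linear form $\ell$ of norm one and a smooth function $\psi$ with*
$$\Theta_\ell+\mathcal L\psi\ge-4\varepsilon\kappa\quad\text{on }E.$$

*Proof.* **Step 1: constants.** Let $E_1$ be a compact neighbourhood of $E$. Choose a compact identity neighbourhood $W\subset M/V$ such that
$$w^*(\Theta_\ell+\varepsilon\kappa)\le\Theta_\ell+3\varepsilon\kappa\quad\text{on }E_1\qquad(w\in W,\ \|\ell\|=1).\tag{8}$$
Choose finitely many nonempty open sets $B_j\subset WE_1$ such that each set $Wy$ with $y\in E_1$ contains one of them. Take $E'\supset WE_1$ and $c$ from (2). Let $E''$ be a compact neighbourhood of $E'$. Choose $c_1>0$ with $\Theta_\ell+\varepsilon\kappa\le c_1\kappa$ on $E''$ whenever $\|\ell\|=1$.

Near each point of $E''$, in its leaf, there is a holomorphic section $\sigma$ of $\pi$ such that the first and second derivatives of $s\circ\sigma$ have a bound depending only on $E''$. To construct it, exponentiate a fixed complement of $V$ in $\mathfrak a$, starting at the point of the fibre where $s=0$.

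The function $(1+|v|^2)^{1/2}$ has bounded first and second derivatives. So for small $\eta>0$, the function $p(v)=\eta(1+|v|^2)^{1/2}$ satisfies
$$\mathcal L\big(p(s\circ\sigma+v)\big)\le\varepsilon\kappa\tag{9}$$
for all these sections and all $v\in V$. Finally, choose $\rho$ so large that
$$b:=\eta\rho-2>\eta+cc_1.$$

**Step 2: a psh function with an affine upper bound.** We construct a form $\ell$ of norm one and a continuous leafwise psh function $F$, defined near the set $\{\pi\in E',\ |s|\le\rho\}$, such that on this set
$$F\le\ell\circ s+1,\qquad F(x_1)=0\ \text{ for some }x_1\text{ with }s(x_1)=0.\tag{10}$$

Let $R>2\rho$. By Lemma 3.1(a), some smooth $u$ has $\mathcal Lu>0$ on $\{\pi\in E'',\ |s|\le2R\}$. Let $t$ be its maximum on $\{\pi\in E',\ |s|\le R\}$, attained at $x_*$. Since $u$ is strictly psh on fibres, $u<t$ on $\{\pi\in E',\ |s|<R\}$. Thus $s(x_*)=R\nu$ for a unit vector $\nu$.

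On the open set $\{\pi\in\operatorname{int}E'',\ |s|<R,\ u<t\}$, define
$$\delta(x)=\sup\Big\{r\le R:\max_{|v|\le r}u(x+v)<t\Big\}.$$
The maximum here is continuous in $(x,r)$ and strictly increasing in $r$, so $\delta$ is continuous.

Over a small ball in a leaf, the Hartogs domain $\{(x,z):|z|<\delta(x)\}$ is defined by
$$|z|<R,\qquad\max_{|v|\le1}u(x+zv)<t.$$
It is therefore pseudoconvex. By Hartogs' theorem, $-\log\delta$ is leafwise psh.

Over $E'$ we have $\delta\ge R-|s|$, with equality at $x_*-\frac R2\nu$. Put
$$F(x)=-\frac R2\log\frac{\delta(x+\frac R2\nu)}{R/2},\qquad\ell(v)=\operatorname{Re}\langle v,\nu\rangle,\qquad x_1=x_*-R\nu.$$
Then $F(x_1)=0$ and $s(x_1)=0$. For $|s|\le\rho$,
$$R-\big|s+\tfrac R2\nu\big|=\tfrac R2-\ell(s)+O(\rho^2/R).$$
Hence $F\le\ell\circ s+O(\rho^2/R)$ over $E'$, with an absolute implied constant once $R\ge4\rho$. Taking $R$ large gives (10).

**Step 3: descent to $Y$.** For $y$ near $E'$, set
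$$\psi_0(y)=\max\{F(x)-\ell(s(x))-p(s(x)):\pi(x)=y,\ |s(x)|\le\rho\}.$$
This function is continuous, and $\max_{E'}\psi_0\ge-\eta$ by (10).

Over a neighbourhood of $E'$, the expression being maximized is less than $-b$ where $|s|=\rho$. So near any point where $\psi_0\ge-b$, the maximum is attained only in the interior. There $\psi_0$ is, locally on the leaf, a supremum of the functions
$$y\mapsto(F-\ell\circ s-p\circ s)(\sigma(y)+v)$$
over a fixed set of vectors $v$. By (9), near such points
$$\mathcal L\psi_0\ge-\Theta_\ell-\varepsilon\kappa.\tag{11}$$

It follows that $\psi_1=\max(\psi_0,-b)$ satisfies $\mathcal L\psi_1\ge-c_1\kappa$ near $E'$. By (2),
$$\sup_{B_j}\psi_1\ge-\eta-cc_1>-b\qquad\text{for all }j.$$
Hence $\psi_2(y)=\max_{w\in W}\psi_1(wy)$ exceeds $-b$ everywhere on $E_1$. Only points where (11) holds contribute to this maximum. By (8), $\mathcal L\psi_2\ge-\Theta_\ell-3\varepsilon\kappa$ on the interior of $E_1$. Smoothing and cutting off give $\psi$. ∎

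**Proof of (C) for $X$.** Suppose that (C) fails. Apply Lemma 5.2 to an exhaustion of $Y$ with $\varepsilon=1/n$. We obtain closed forms $\theta_n=\Theta_{\ell_n}+\mathcal L\psi_n$, and we may assume that $\ell_n\to\ell\ne0$.

For each harmonic $T$, the numbers $T(\theta_n)=T(\Theta_{\ell_n})$ are bounded. By Proposition 3.2(i) and the lower bounds on $\theta_n$, these forms have locally bounded mass. A subsequence converges weakly to a semipositive form with measure coefficients. The smoothings of this limit are closed, so they vanish by (N) for $Y$. The limit is therefore zero.

Thus $T(\Theta_\ell)=0$ for every smooth harmonic $T$. By smoothing, the same holds for every harmonic $T$. This contradicts Lemma 5.1.

**Proof of (N) for $X$.** Proposition 3.2 now applies to $X$. Suppose that $\omega\neq0$ is closed and semipositive. For $v\in V$, write $t_v$ for translation by $v$. Local potentials on leaves give
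$$\partial_z\partial_{\bar z}\,t_{zv}^*\omega=\mathcal L\big(x\mapsto\omega_{x+zv}(v)\big).$$
So for each positive harmonic $T$, the function $z\mapsto T(t_{zv}^*\omega)$ is nonnegative and harmonic on $\mathbb C$, hence constant. Thus
$$T(t_v^*\omega)=T(\omega)\qquad(v\in V).\tag{12}$$

By Proposition 3.2(i), the forms $t_v^*\omega$ have uniformly bounded mass on each compact set. Average them over balls in $V$ of radius tending to infinity, and take a weak limit. The limit is $V$-invariant. It is nonzero by (12), applied to a smooth $T$ with $T(\omega)>0$. Since $V$ is normal, smoothing yields a nonzero $V$-invariant closed semipositive form $\omega_1$.

For $v\in V$, the leafwise $(1,0)$-form $\iota_{\bar v}\omega_1$ is closed by Cartan's formula. It vanishes by Proposition 3.2(iii). So $\omega_1$ descends to $Y$, contradicting (N) for $Y$. This proves Theorem 2.2. ∎

## 6. Proofs of Theorems 1 and 2

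We return to the notation of the introduction.

**Proposition 6.1.** *If $G$ is simply connected and $G/H$ is Kähler, then $H/H^0$ has no non-abelian free subgroup.*

*Proof.* First let $H$ be discrete, and suppose that $F\subset H$ is non-abelian and free. By (Q5), $[F,F]$ is a discrete non-abelian free subgroup of the algebraic group $[G,G]$. Lemma 2.1 gives an admissible triple $(G_1,A,\Gamma)$. Pull back the Kähler form by the immersion $G_1/\Gamma\to G/H$. Its restriction to the leaves contradicts (N).

For general $H$, let $N=N_G(H^0)$. The $N^0$-orbit of $eH$ is Kähler, and it is a discrete quotient of the group $N^0/H^0$. Apply the first case to the universal cover of that group. Since free subgroups lift along surjections, $(H\cap N^0)/H^0$ has no non-abelian free subgroup.

Now lift a hypothetical non-abelian free subgroup of $H/H^0$ to $F\subset H$. The group $N\cap[G,G]$ is algebraic by (Q5), so it has finitely many components. A finite-index subgroup of $[F,F]$ therefore lies in $N^0$. This is a contradiction. ∎

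We also need a description of Stein solvmanifolds. Its proof follows the algebraic hull method of [HO, GO].

**Lemma 6.2.** *A Stein homogeneous manifold $R/H$ with $R$ solvable has a finite cover $\mathbb C^a\times N/\Delta$, with $N$ and $\Delta$ as in Theorem 2.*

*Proof.* Take $R$ simply connected. By [HM], it is a closed normal subgroup of a solvable algebraic group $R_a=T\ltimes R$, where $T$ is a maximal torus. Let $\bar H$ be the Zariski closure of $H$. After passing to finite index, $\bar H$ is connected and, by (Q1), $H/H^0$ is nilpotent.

The group $\bar H$ normalizes $H^0$. Its quotient by the Zariski closure of $H^0$ is nilpotent. That closure acts trivially on $\bar{\mathfrak h}/\mathfrak h$, because $H^0$ does. Hence $\bar H/H^0$ is nilpotent.

Write $R_a=T\ltimes U$ and $\bar H=T_H\ltimes U_H$ with $U_H\subset U$ unipotent, conjugating $T$ so that it contains $T_H$. Compose $\bar H\to R_a/R=T$ with a retraction onto $T_H$, and let $N_0$ be the kernel. Then $\bar H=T_H\ltimes N_0$, the group $N_0$ is simply connected, and $H\subset N_0$.

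Choose a $T_H$-stable chain of subalgebras from $\mathfrak u_H$ to $\mathfrak u$, each an ideal of codimension one in the next. Products of exponentials of complementary weight vectors form a $T_H$-stable submanifold $W\cong\mathbb C^b$ with $W\times U_H\cong U$. Therefore
$$R\cong T\backslash R_a\cong(W\times\bar H)/T_H\cong W\times N_0,$$
equivariantly for right multiplication by $H$. Thus $R/H\cong\mathbb C^b\times N_1/\Delta$, where $N_1=N_0/H^0$ is simply connected and nilpotent and $\Delta=H/H^0$ is discrete.

By Malcev's theorem, $\Delta$ is cocompact in a connected real subgroup $N_{\mathbb R}\subset N_1$. This subgroup is totally real, since a Stein manifold contains no nonconstant relatively compact entire curve. Let $N\subset N_1$ be its complexification. Another chain of subalgebras gives $N_1/\Delta\cong\mathbb C^{b'}\times N/\Delta$. ∎

### The fibrations

Parabolic subgroups of $P$ are parabolic in $G$. So $H$ lies in no proper parabolic subgroup of $P$. To study $P/H$, replace $P$ by its universal cover $S\ltimes R$, with $S$ semisimple and $R$ the radical, and replace $H$ by its preimage. Let $q$ be the projection to $S$.

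By (Q5), the Zariski closure of $q(H)$ is reductive. Let $L$ be its identity component. By Proposition 6.1 and (Q3), the quotient of $L$ by the Zariski closure of $q(H^0)$ is solvable. A linear Lie algebra and its algebraic hull have the same derived algebra. Hence $q(\mathfrak h)$ contains the semisimple algebra $[\mathfrak l,\mathfrak l]$.

Put $G_1=L\ltimes R$ and $H_1=H\cap G_1$. Then $H_1$ is normal of finite index in $H$, and $G_1=(\operatorname{Rad}G_1)H^0$. Thus $F=G_1/H_1$ is a Kähler solvmanifold. By (Q1), its holomorphic reduction has Cousin fibre $C_1=I_1/H_1$ and Stein base $Z_0=G_1/I_1$. We have
$$P/H_1=S\times_LF\longrightarrow P/I_1=S\times_LZ_0.\tag{13}$$
Since $S/L$ is affine, $P/I_1$ is Stein by (Q4). So (13) is the holomorphic reduction of $P/H_1$.

The deck group $H/H_1$ permutes the fibres of (13), so $H$ normalizes $I_1$. Put $I=HI_1$. Then $P/I$ is a finite quotient of $P/I_1$, hence Stein.

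Every automorphism of a Cousin group as a complex manifold is affine, because its derivative is constant. Its linear part preserves the lattice. So $I_1^0$ acts on $C_1$ by translations, and it acts transitively. The deck transformations of the finite cover $C_1\to I/H$ commute with this action, so they are translations. Therefore $C=I/H$ is a Cousin group, and $P/H\to P/I$ is the holomorphic reduction.

This proves assertion 1. Lemma 6.2 gives the description of $Z$ in assertion 2, as follows. Let $Z_0'\to Z_0$ be the finite cover from that lemma. A finite cover $\hat L$ of $L$ acts on $Z_0'$, but $L$ itself might not, so we choose the cover more carefully. The proof of the lemma applies to every cover lying above one fixed finite cover. The image of $\pi_1(L)$ in $\pi_1(Z_0)$ is central, since it comes from loops of automorphisms. We show below that the cover can be taken to contain this image.

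The two conditions used in Lemma 6.2 are that the isotropy group have connected Zariski closure and that its component group be nilpotent. The first implies the second here. Indeed, a finite-index subgroup has the same Zariski closure $\bar H$, and the proof applied to that subgroup shows that $\bar H/H^0$ is nilpotent. It thus suffices to arrange connectedness with a hull adapted to $L$.

Let $T_L$ be the connected centre of $L$. The solvable group $T_L\ltimes R$ is transitive on $Z_0$. By the Hochschild–Mostow construction [HM], $G_1$ embeds as a closed normal subgroup in an algebraic group $G_a=T'\ltimes G_1$, with $T'$ a torus centralizing $L$. Let $I_2\subset I_1$ be the intersection of $I_1$ with the identity component of its Zariski closure in $G_a$, and put $Z_0'=G_1/I_2$. This finite cover carries an action of $L$.

Since $I_2^0$ contains a Levi subgroup of $G_a$, the radical of $G_a$ is transitive on $G_a/I_2\cong T'\times Z_0'$. Write $\bar I_2=L_2\ltimes U_2$ with $L_2$ connected and reductive and $U_2$ unipotent. As in Lemma 6.2, $\bar I_2/I_2^0$ is nilpotent. Let $T_2$ be the connected centre of $L_2$. After conjugation, $L_2\subset T'L$ and $L_2\supset[L,L]$. With $U$ the unipotent radical of $G_a$ and $W$ a $T_2$-stable complement to $U_2$ in $U$, we get
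$$G_a/I_2\cong (T'L)\times_{L_2}\big(W\times\bar I_2/I_2\big).$$
Here $W$ may be taken $L_2$-stable and linear, by choosing $L_2$-stable complements along the lower central series of $U$. The group $[L,L]$ acts trivially on $\bar I_2/I_2$, and $T_2$ acts on it through the centre of $\bar I_2/I_2^0$. Dividing by $T'$ shows that $Z_0'$ is a vector bundle over a Stein nilmanifold, on which $L$ acts through a central torus. In particular $\pi_1(Z_0')$ is nilpotent.

The vector bundle is pulled back, before division by $T'$, from the homogeneous bundle $(T'L)\times_{L_2}W$ over the torus $T'L/L_2$. The principal bundle $T'L\to T'L/L_2$ has a holomorphic section, because $L_2$ is connected and a maximal torus of $L_2$ is a direct factor of one of $T'L$. So this bundle is trivial. Its restriction to the slice $Z_0'\subset T'\times Z_0'$ is trivial too. The last paragraph of the proof of Lemma 6.2 now gives $Z_0'\cong\mathbb C^a\times N/\Delta$. Thus $P/I_2=S\times_LZ_0'$ is the required finite cover of $Z$.

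### The principal bundle

Let $I^t\subset I$ be the open subgroup acting on $C$ by translations. It has finite index by (Q1) and the equality $I_1=(I_1\cap\operatorname{Rad}G_1)H^0$. The kernel of the surjection $I^t\to C$ is $H\cap I^t$. Returning to the original group $G$, we obtain the principal $C$-bundle
$$G/(H\cap I^t)\to G/I^t.$$

If $C$ is compact, average the Kähler form over $C$ to obtain $\omega$. For $v\in\operatorname{Lie}C$, the $(1,0)$-forms $\iota_{\bar v}\omega$ are invariant and closed, hence holomorphic. Their values on the fundamental vector fields form a definite Hermitian matrix, up to a constant factor. Its entries are holomorphic, so it is constant. Linear combinations of these forms therefore give a closed holomorphic connection form. This proves assertion 3.

### The fundamental group

By (Q1), a finite cover of $F$ is a principal $C_1$-bundle over a Stein solvmanifold. So the polycyclic group $\pi_1(F)$ is virtually a central extension of a nilpotent group, and it is virtually nilpotent.

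The manifolds $S/L$ and $G/P$ are simply connected. Hence $\pi_1(F)$ surjects onto $\pi_1(P/H_1)$, which has finite index in $\pi_1(P/H)$, and $\pi_1(P/H)$ surjects onto $\pi_1(X)$. This proves Theorem 1, since a discrete isotropy group is a quotient of $\pi_1(X)$.

### The non-compact dimension

Call a manifold *tame* if its top nonzero homology group with $\mathbb Z_2$ coefficients is $\mathbb Z_2$. We use three facts.

- A solvmanifold is a vector bundle over a compact solvmanifold [AT]. So it is aspherical and tame, with top degree equal to the Hirsch rank of its fundamental group.
- A bundle with tame fibre over a simply connected tame base is tame, and $d$ is additive. This follows from the Serre spectral sequence.
- If a finite regular cover of a manifold is tame, then the manifold is tame and has the same $d$.

For the last fact, let $\Phi$ be the deck group and $m$ the top degree upstairs. The cellular chains upstairs form a bounded complex of free $\mathbb Z_2[\Phi]$-modules. These modules are injective. So the acyclic part above degree $m$ splits off, leaving a complex of projective modules in degrees at most $m$. On projective modules, the norm map identifies coinvariants with invariants. The homology downstairs therefore vanishes above degree $m$ and equals $\mathbb Z_2^\Phi=\mathbb Z_2$ in degree $m$.

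Hirsch ranks add, so $d_F=d_{C_1}+d_{Z_0}$. Also $d_{Z_0}=2a+\dim_{\mathbb C}N$. The manifold $S/L$ retracts onto a compact real form, so $d_{S/L}=\dim_{\mathbb C}S/L$. Apply the three facts to both sides of (13), to their finite quotients, and to $X\to G/P$. This gives the formulas in assertion 2 and completes the proof of Theorem 2. ∎

## 7. Proofs of Theorem 3 and the corollaries

Write $C=\mathbb C^n/\Lambda$, and let $\Lambda_{\mathbb R}$ be the real span of $\Lambda$.

**Proof of Theorem 3.** Suppose that $G/H$ is Kähler. By Theorem 2, a finite cover $X'$ is a principal $C$-bundle over a Stein manifold $Z'$ that finitely covers $Z$. Average the Kähler form $\omega$ over the compact torus $\Lambda_{\mathbb R}/\Lambda$.

For $\xi,\eta\in\Lambda_{\mathbb R}$, the form $\iota_\xi\omega$ is closed and the function $\omega(\xi,\eta)$ is constant. The period of $\iota_\xi\omega$ on the loop $\lambda\in\Lambda$ is $\omega(\xi,\lambda)$. Hence the rational subspace
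$$\mathfrak e=\ker\big(\Lambda_{\mathbb R}=H_1(C,\mathbb R)\to H_1(X',\mathbb R)\big)$$
lies in the kernel of $\omega|_{\Lambda_{\mathbb R}}$. Positivity of $\omega$ gives $i\mathfrak e\cap\Lambda_{\mathbb R}=0$. Therefore
$$D=(\mathfrak e+i\mathfrak e)/(\Lambda\cap\mathfrak e)$$
is a closed subgroup of $C$ isomorphic to $(\mathbb C^*)^k$, with $k\le d_C$.

The Chern class of $X'\to Z'$ evaluates on $H_2(Z',\mathbb Z)$ as the transgression, whose image lies in $\mathfrak e$. So the Chern class of the principal $C/D$-bundle $X'/D\to Z'$ evaluates to zero. Since $H_1(Z',\mathbb Z)$ is finitely generated, this class is torsion. It is then the Bockstein of a degree-one class with finite coefficients, so it vanishes on a finite cover of $Z'$.

On that cover, the $C/D$-bundle is holomorphically trivial by the exponential sequence and Cartan's Theorem B. After replacing $X'$ by its pullback, we obtain an equivariant holomorphic map $X'\to C/D$. Its zero fibre $\widetilde Z$ is a principal $D$-bundle over the base, and $X'=\widetilde Z\times_DC$.

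Conversely, let $X'=\widetilde Z\times_DC$ have Stein base $Z'$, and let $q:X'\to C/D$ be the projection. A partition of unity gives a smooth $C$-equivariant map $h:X'\to\mathbb C^n/\Lambda_{\mathbb R}$. Let $h_j$ be its real coordinates.

The forms $i\partial\bar\partial h_j$ come from $Z'$. Since $Z'$ is Stein, it has a strictly psh function $\rho$ for which all the functions $h_j+\rho$ are psh. Let $\omega_0$ be a flat Kähler form on $C/D$. Then
$$q^*\omega_0+i\partial\bar\partial\Big(\rho+\sum_je^{h_j+\rho}\Big)$$
is closed and semipositive. A null vector is vertical and lies in $\operatorname{Lie}D\cap\Lambda_{\mathbb R}\cap i\Lambda_{\mathbb R}$. It generates a relatively compact complex one-parameter subgroup of the Stein group $D$, so it is zero. Thus $X'$ is Kähler. Summing over the sheets of the covering gives a Kähler form on $G/H$. ∎

**Proof of Corollary 4.** By Theorem 2, $\dim S/L+2a+\dim N\le3$.

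The manifold $S/L$ is the complexification of a simply connected compact homogeneous space of dimension at most three. So it is a point, $Q_2$, or $SL_2(\mathbb C)$. A nilpotent group of dimension at most three is abelian or Heisenberg. Every lattice in the real Heisenberg group contains a copy of the integer Heisenberg group with finite index. A principal $\mathbb C^*$-bundle over $Q_2$ is trivial or finitely covered by $SL_2(\mathbb C)$. These facts give the table.

Now apply the proof of Theorem 3 to $P/H$. If the $D$-bundle is trivial, we obtain (a). Otherwise $d_C\ge k\ge1$, so $d_Z\le2$, and we may take its base from the table. The base has nonzero $H^2$, so it is $(\mathbb C^*)^2$ or $Q_2$, and $k=d_C=1$. The $\mathbb C^*$-bundles over these Stein bases are the powers of $\mathcal H\to(\mathbb C^*)^2$ and of $SL_2(\mathbb C)\to Q_2$. This gives (b).

All the listed manifolds are homogeneous. They are Kähler by the last part of the proof of Theorem 3, which does not use the hypothesis on parabolic subgroups. ∎

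The manifold $\mathcal H\times_{\mathbb C^*}C$ is a discrete quotient of a complex Lie group, and its fundamental group is not virtually abelian. So the product decomposition of [AG] for discrete isotropy does not extend to $d_X=3$.

**Proof of Corollary 5.** Suppose that $\mathcal O(G/H)=\mathbb C$ and that $H$ lies in no proper parabolic subgroup. If $G/H$ is Kähler, then $P=I=G$ in Theorem 2, so $G/H$ is a Cousin group. This answers the question of Gilligan and Oeljeklaus.

For Akhiezer's question we use the smoothing argument of Oeljeklaus and Richthofer. Let $\mathcal D\subset G$ be a right $H$-invariant hypersurface. Its right stabilizer $J\supset H$ is a closed complex subgroup.

Smoothing the integration current of $\mathcal D$ by left translations gives closed semipositive forms on $G/J$. A vector in $\mathfrak g$ that is null for all of them defines a left-invariant vector field tangent to $\mathcal D$, so it lies in $\mathfrak j$. A convergent series of these forms is therefore a Kähler form on $G/J$.

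The subgroup $J$ inherits both hypotheses from $H$, so $G/J$ is a Cousin group. The connected group $G$ acts on it by translations. Hence $[G,G]\subset J$. ∎

## References

[AG] S. R. Ahmadi, B. Gilligan, *Classification of Kähler homogeneous manifolds of non-compact dimension two*, Ann. Sc. Norm. Super. Pisa (5) 17 (2017), 1231–1254; arXiv:1501.07558.

[Ak] D. Akhiezer, *Invariant analytic hypersurfaces in complex nilpotent Lie groups*, Ann. Global Anal. Geom. 2 (1984), 129–140.

[AT] L. Auslander, R. Tolimieri, *Splitting theorems and the structure of solvmanifolds*, Ann. of Math. 92 (1970), 164–173.

[BaO] W. Barth, M. Otte, *Invariante holomorphe Funktionen auf reduktiven Liegruppen*, Math. Ann. 201 (1973), 97–112.

[Be] F. Berteloot, *Existence d'une structure kählérienne sur les variétés homogènes semi-simples*, C. R. Acad. Sci. Paris 305 (1987), 809–812.

[BO] F. Berteloot, K. Oeljeklaus, *Invariant plurisubharmonic functions and hypersurfaces on semisimple complex Lie groups*, Math. Ann. 281 (1988), 513–530.

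[BR] A. Borel, R. Remmert, *Über kompakte homogene Kählersche Mannigfaltigkeiten*, Math. Ann. 145 (1962), 429–439.

[FG] R. Farooki, B. Gilligan, *Plurisubharmonic functions and pseudoconcavity on complex solvmanifolds*, arXiv:2612.04746.

[G1] B. Gilligan, *Invariant analytic hypersurfaces in complex Lie groups*, Bull. Austral. Math. Soc. 70 (2004), 343–349.

[G2] B. Gilligan, *The holomorphic reduction of pseudoconvex homogeneous manifolds*, arXiv:2611.24922.

[GMO] B. Gilligan, C. Miebach, K. Oeljeklaus, *Homogeneous Kähler and Hamiltonian manifolds*, Math. Ann. 349 (2011), 889–901.

[GO] B. Gilligan, K. Oeljeklaus, *Two remarks on Kähler homogeneous manifolds*, Ann. Fac. Sci. Toulouse (6) 17 (2008), 73–80.

[GOR] B. Gilligan, K. Oeljeklaus, W. Richthofer, *Homogeneous complex manifolds with more than one end*, Canad. J. Math. 41 (1989), 163–177.

[Hi] A. Hirschowitz, *Le problème de Lévi pour les espaces homogènes*, Bull. Soc. Math. France 103 (1975), 191–201.

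[HM] G. Hochschild, G. D. Mostow, *On the algebra of representative functions of an analytic group II*, Amer. J. Math. 86 (1964), 869–887.

[HO] A. Huckleberry, E. Oeljeklaus, *On holomorphically separable complex solv-manifolds*, Ann. Inst. Fourier 36, no. 3 (1986), 57–65.

[Hu] J. Humphreys, *Linear Algebraic Groups*, Springer, 1975.

[MM] Y. Matsushima, A. Morimoto, *Sur certains espaces fibrés holomorphes sur une variété de Stein*, Bull. Soc. Math. France 88 (1960), 137–155.

[OR1] K. Oeljeklaus, W. Richthofer, *Recent results on homogeneous complex manifolds*, Lecture Notes in Math. 1277, Springer, 1987, 78–119.

[OR2] K. Oeljeklaus, W. Richthofer, *On the structure of complex solvmanifolds*, J. Differential Geom. 27 (1988), 399–421.

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Si] N. Sibony, *Pseudoconvex domains with smooth boundary in projective spaces*, arXiv:2004.14694.

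[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976), 225–255.

[Ti] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972), 250–270.
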